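\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb}
\usepackage{tikz}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}{Proposition}

\newenvironment{proof}[1][Proof]{\begin{trivlist}
    \item[]{\it #1.}\ }{\quad $\square$\end{trivlist}}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\epsilon{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}

\title{D\"urer's problem,\\ coherent triangulations,\\ and NP-hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that it is NP-hard to decide whether a convex polytope in $\R^3$ can be cut along edges and unfolded into one piece without overlap. Moreover, for every $\epsilon>0$ it is NP-hard to tell polytopes with $n$ faces that unfold in one piece from those that need more than $n^{1-\epsilon}$ pieces. Both statements hold for simplicial polytopes with polynomially bounded integer coordinates. The polytopes are nearly flat lifts of coherent triangulations. We give a necessary and a sufficient condition for such a lift to unfold, and we construct triangulations in which the cuts are forced to choose a satisfying assignment of a given formula. In particular, not every convex polytope has a net.
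\end{abstract}

\section{Introduction}
In 1975 G.~C.~Shephard \cite{She} asked whether every convex polytope has a net. The question bears the name of D\"urer, who published nets in 1525, and Gr\"unbaum \cite{Gru} conjectured a positive answer. We prove the following.

\begin{thm} \label{thm:Hard}
It is NP-hard to decide whether a convex polytope $P\subset\R^3$ has a net. This remains true for simplicial polytopes whose vertices have integer coordinates bounded by a fixed power of the number of faces.
\end{thm}

The terms have the following meaning.

\begin{dfn}
An \emph{edge unfolding} of $P$ is a choice of edges, called hinges, that form a forest in the dual graph. The other edges are cut. The components of the forest are the \emph{pieces}. Each piece is laid out in the plane by placing hinged faces side by side. The unfolding is \emph{non-overlapping} if within each piece the faces have disjoint interiors.

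Let $\nu(P)$ be the least number of pieces in a non-overlapping edge unfolding. A \emph{net} is such an unfolding with one piece.
\end{dfn}

To determine $\nu(P)$ is the fewest nets problem of \cite[Chapter 22]{DO}. A polytope with $n$ faces can always be cut into $n$ pieces. The next theorem contains Theorem \ref{thm:Hard} and shows that, unless $\mathrm{P}=\mathrm{NP}$, no efficient algorithm has a much better approximation ratio than this trivial one.

\begin{thm} \label{thm:Gap}
For every $\epsilon\in(0,1)$ there is a polynomial time algorithm that turns a Boolean formula $\Phi$ into a simplicial convex polytope $P$ with the following properties, where $n$ is the number of faces of $P$.
\begin{enumerate}
\item The vertices have integer coordinates bounded by a fixed power of $n$.
\item If $\Phi$ is satisfiable, then $P$ has a net that is a simple polygon.
\item If $\Phi$ is not satisfiable, then $\nu(P)>n^{1-\epsilon}$.
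\end{enumerate}
\end{thm}

Any unsatisfiable formula thus yields a counterexample to Gr\"unbaum's conjecture, which is still listed as open in \cite{MIT}.

D\"urer's problem is a converse to Alexandrov's theorem \cite{Al}, which recovers a convex polytope from a development of its boundary. The sides of a development need not be edges of the polytope. Bobenko and Izmestiev \cite{BI} find the true edges by deforming a weighted Delaunay triangulation, and Kane, Price and Demaine \cite{KPD} turned their proof into a pseudopolynomial algorithm. By Theorem \ref{thm:Hard}, the way back, from a polytope to a net, admits no pseudopolynomial algorithm unless $\mathrm{P}=\mathrm{NP}$.

For non-convex polyhedra results of this kind are known. Polyhedra with convex faces and without a net are given in \cite{Bern}, and polyhedra that need arbitrarily many pieces in \cite{DDE}. Abel and Demaine \cite{AD} proved strong NP-completeness for orthogonal polyhedra. In the convex case, Ghomi \cite{Gho} showed that every polytope has a net after a suitable affine map, and O'Rourke \cite{OR} unfolded nearly flat caps with acute triangular faces.

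Closest to our work are the papers of Tarasov \cite{Tar} and of Barvinok and Ghomi \cite{BG}. They construct convex surfaces that cannot be unfolded along a prescribed graph of geodesics. Their tool is Tarasov's condition: in a nearly flat cap, every cut must lead away from the center of the curvature behind it. We use this condition as well. In \cite{Tar,BG} the graph and the curvatures are chosen independently of each other, and the geodesics are not edges. The true edges of a simplicial cap project to a coherent triangulation, that is a weighted Delaunay triangulation \cite[Section 2.5]{BI}, and the heights that produce this triangulation also determine the curvatures. Our construction has to respect both constraints. In addition, it has to produce a net whenever the formula is satisfiable.

The proof goes as follows.

In Section \ref{sec:Flat} we lift a triangulation that is built in a bounded number of steps, each step on a much smaller vertical scale than the one before. The cuts of an unfolding form a rooted forest. We prove Tarasov's necessary condition with polynomial bounds, and we complement it by a sufficient condition.

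Section \ref{sec:Traps} introduces two configurations of bounded size. A \emph{pointer} forces a cut to arrive at a given vertex from a given direction. Three pointers around an acute triangle produce an odd cycle of negations. The result is a \emph{trap}: a triangle that can be unfolded only if a cut enters it from one of its corners.

In Section \ref{sec:Formula} we encode a formula. Pointers launch cuts that carry much curvature and therefore cannot turn back. They run through channels in which they repeatedly choose one of two sides. A vertex on such a cut cannot enter a trap that lies behind it. Thus the traps restrict the choices, and we arrange them to express the clauses.

Section \ref{sec:Proof} contains the proof of Theorem \ref{thm:Gap}. The existence of pointers and traps is postponed to Section \ref{sec:Lemmas}.

We do not show that the problem lies in NP, since an exact test for overlap involves sums of many square roots. Our polytopes have very thin faces. It would be interesting to know what happens for polytopes with acute faces.

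\section{Nearly flat polytopes and cut forests} \label{sec:Flat}
This section translates questions about overlap into plane geometry.

Throughout, $N\ge2$ is an integer that measures the size of the input. We write $O(x)$ for a quantity of absolute value at most $N^\gamma x$, and $\Theta(x)$ for a number between $N^{-\gamma}x$ and $N^\gamma x$, where $\gamma$ is an absolute constant. Thus \emph{$O(1)$ means polynomially bounded.} We put
$$
\tau=N^{-\gamma_0},
$$
where the integer $\gamma_0$ is a sufficiently large absolute constant. None of the exponents $\gamma$ depends on $\gamma_0$. By $x^\perp$ we denote the vector $x$ rotated by $+\frac\pi2$.

\subsection{Graded triangulations}
Let $\Delta=ABC$ be a triangle with acute angles at $A$ and $B$, and with $AB$ on the horizontal axis.

\begin{dfn} \label{dfn:Graded}
Let $T_0=\{\Delta\},T_1,\ldots,T_J=T$, with $J\le200$, be triangulations of $\Delta$, each subdividing the preceding one and having no further vertices on $\partial\Delta$. Suppose that all vertices have integer coordinates of size $O(1)$. The \emph{order} of an interior edge of $T$ is the least $j$ such that the edge lies in an edge of $T_j$.

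We call $T$ \emph{graded} if for every $j\ge1$ a continuous function $h_j$ is given that vanishes on $\partial\Delta$, is affine with gradient $O(1)$ on the triangles of $T_j$, and is concave across every edge of order $j$, with a gradient jump of length $\Theta(1)$.

The \emph{rank} of an interior vertex is the least sum of the orders of two non-parallel edges at it.
\end{dfn}

A vertex that appears at step $j$ has rank $2j$ if it lies inside a triangle of $T_{j-1}$, and rank $i+j$ if it subdivides an edge of order $i$. The simplest step is \emph{stacking}: a point inside a triangle is joined to the three corners. For this step we let $h_j$ be $1$ at the new vertices and $0$ at the old ones.

Take the values of $\sum_j\tau^jh_j$ at the vertices of $T$, round them to the nearest multiples of $\tau^{J+1}$, and interpolate affinely on the triangles. Call the result $h$, and put
$$
P(T)=\{(x,z)\in\Delta\times\R\mid 0\le z\le h(x)\}.
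$$

\begin{lem} \label{lem:Lift}
The set $P(T)$ is a simplicial convex polytope whose faces are the base $\Delta$ and the lifted triangles of $T$. The angle deficit at an interior vertex $v$ of rank $k$ is $\kappa_v=\Theta(\tau^k)$.
\end{lem}
\begin{proof}
The functions $h_i$ with $i<j$ are affine across an edge of order $j$. Hence the jump of $\nabla h$ across this edge is $\tau^j$ times the jump of $\nabla h_j$, up to $O(\tau^{j+1})$. So $h$ is strictly concave across every interior edge, which proves the first claim.

The gradients of $h$ on the triangles around $v$ are the vertices of a convex polygon, and $\kappa_v$ is the integral of $(1+|g|^2)^{-3/2}\,dg$ over this polygon. Since $\nabla h=O(\tau)$, this is its area up to a factor of at most $2$. The sides $e_i$ of the polygon are the gradient jumps, and they are orthogonal to the edges at $v$. The area lies between $\frac12\max|\det(e_i,e_j)|$ and $\sum|\det(e_i,e_j)|$. The sine of the angle between two non-parallel edges is $\Theta(1)$, and the second claim follows.
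\end{proof}

For a non-empty set $Y$ of interior vertices put
$$
\kappa(Y)=\sum_{y\in Y}\kappa_y,\qquad c(Y)=\frac1{\kappa(Y)}\sum_{y\in Y}\kappa_y\,y.
$$
The elements of least rank in $Y$ are its \emph{leaders}. They carry all but a fraction $O(\tau)$ of $\kappa(Y)$. Hence, for a vertex $v$ and an integer vector $\rho=O(1)$,
\begin{equation} \label{eqn:Leaders}
\la\rho,y-v\ra>0\ \mbox{ for all leaders }y\quad\Longrightarrow\quad\la\rho,c(Y)-v\ra>\tfrac12 .
\end{equation}

\subsection{Cut forests}
Let $\Delta'\subset\Delta$ be a triangle that is a union of triangles of $T$ and has no vertices on its boundary except for its corners. A \emph{cut forest} in $\Delta'$ assigns to every vertex $v$ inside $\Delta'$ a neighbor $v^*$, its \emph{parent}, so that iteration always leads to a corner. We speak of children and descendants in the usual way; a vertex is not its own descendant. A vertex without children is a \emph{leaf}. If $v$ is not a leaf, then $c(v)$ stands for $c(Y)$, where $Y$ is the set of its descendants.

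Order the edges and triangles at $v$ counterclockwise, starting from $vv^*$, or from the outside if $v$ is a corner. A \emph{bundle} at $v$ is a non-empty set of consecutive children. Its \emph{load} consists of these children and all their descendants.

Suppose that the cut edges of an unfolding of $P(T)$ inside $\Delta'$ are exactly the edges $vv^*$ of a cut forest. They do not separate $\Delta'$, so the triangles of $\Delta'$ belong to one piece. For each of them let $\psi_F:F\to\R^2$ be the affine map that lifts $F$ and lays it out. Its differential is $O(\tau)$-close to a rotation, and the rotations of hinged triangles differ by $O(\tau)$. We can therefore place the piece so that every $\psi_F-\mathrm{id}$ is $O(\tau)$ together with its differential.

\begin{lem} \label{lem:Gap}
Let $F$ precede $F'$ at the vertex $v$, and let the children of $v$ between $F$ and $F'$ form a bundle with load $Y$. Then
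$$
\psi_F(v)-\psi_{F'}(v)=\kappa(Y)\left((v-c(Y))^\perp+O(\tau)\right).
$$
\end{lem}
\begin{proof}
Let $\mu_y$ be the total angle deficit of $y$ and its descendants. The directed edge $yy^*$ has a left and a right image in the layout. The left edge vector is the right one rotated by $\mu_y$. This follows by induction from the leaves: going counterclockwise around $y$ from the left image to the right one, we turn by $2\pi-\kappa_y$ inside the faces and by $-\mu_z$ at each child $z$.

Thus the difference of the two edge vectors is $\mu_y((y^*-y)^\perp+O(\tau))$. Let $G_y$ be the difference of their endpoints, left minus right. The difference of their initial points is the sum of $G_z$ over the children $z$ of $y$, so
$$
G_y=\sum_{z^*=y}G_z+\mu_y\left((y^*-y)^\perp+O(\tau)\right).
$$
Likewise, $\psi_F(v)-\psi_{F'}(v)$ is the sum of $G_z$ over the bundle. It remains to note that $\sum_{y\in Y}\mu_y(y^*-y)=\sum_{y\in Y}\kappa_y(v-y)$ and $\sum_{y\in Y}\mu_y=O(\kappa(Y))$.
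\end{proof}

\subsection{A necessary condition}
\begin{dfn}
A cut forest in $\Delta'$ is \emph{admissible} if
\begin{equation} \label{eqn:Adm}
\la v^*-v,\,c(v)-v\ra<\tfrac12
\end{equation}
for every vertex $v$ inside $\Delta'$ that is not a leaf.
\end{dfn}
By (\ref{eqn:Leaders}), an admissible forest obeys the following \emph{angle rule}: if $v$ is not a leaf, then some leader $y$ of its descendants satisfies $\angle yvv^*\ge\frac\pi2$.

The next proposition is Tarasov's condition \cite{Tar}, \cite[Section 4]{BG}, in the quantitative form that we need.

\begin{prp} \label{prp:Nec}
If the cut edges of a non-overlapping unfolding form a cut forest inside $\Delta'$, then this forest is admissible.
\end{prp}
\begin{proof}
Suppose that (\ref{eqn:Adm}) fails at $v$. Put $e=v^*-v$, and let $F$ and $F'$ be the triangles to the left and to the right of this edge. Let $\mu=O(\tau)$ be the total angle deficit of the descendants of $v$. We have $\la(c(v)-v)^\perp,e^\perp\ra\ge\frac12$. Hence for a suitable positive $\Lambda=O(1)$ the vector
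$$
d=\Lambda e+(c(v)-v)^\perp
$$
lies inside the angle of $F$ at $v$, at distance $\Theta(1)$ from its sides. By Lemma \ref{lem:Gap},
$$
\psi_{F'}(v+\mu\Lambda e)=\psi_F\bigl(v+\mu(d+O(\tau))\bigr).
$$
The argument on the left lies in $F'$, and the one on the right in the interior of $F$. So the two faces overlap.
\end{proof}

\subsection{A sufficient condition}
Condition (\ref{eqn:Adm}) concerns faces with a common edge. To obtain a net we also have to separate faces with a common vertex.

Let $z_1,\ldots,z_k$ be the children of an interior vertex $v$ in their order, and put $z_0=z_{k+1}=v^*$. The \emph{inner angle} of the bundle $z_i,\ldots,z_j$ is the closed angle swept counterclockwise from $vz_i$ to $vz_j$. Its \emph{outer angle} is swept counterclockwise from $vz_{j+1}$ to $vz_{i-1}$. Either may be a single ray. The outer angle contains the edges to $v^*$ and to all children outside the bundle.

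\begin{dfn}
A bundle at $v$ is \emph{safe} if there are integer vectors $\rho$ in its inner angle and $\rho'$ in its outer angle, both of size $O(1)$, such that
$$
\la\rho,y-v\ra>0>\la\rho',y-v\ra
$$
for all leaders $y$ of its load.
\end{dfn}

\begin{prp} \label{prp:Suff}
Suppose that $\Delta$ has a cut forest in which $C$ has no children and all bundles at interior vertices are safe. Then cutting $P(T)$ along this forest and along $AC$ and $BC$ gives a net that is a simple polygon.
\end{prp}
\begin{proof}
The cuts form a spanning tree. Represent the base by the mirror image of $\Delta$ in $AB$, and treat it as one more triangle. The triangles then fill a convex kite, and all maps $\psi_F$ are $O(\tau)$-close to the identity. At $A$ and $B$ let the outer angle of every bundle be the exterior angle of the kite. Since $\Delta$ is acute at these corners, the bundles there are safe: take for $\rho$ an edge of the bundle and put $\rho'=-\rho$.

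We show that the images of two triangles $F$ and $F'$ meet only in points that are identified through hinges. Disjoint triangles are at distance $\Theta(1)$ and stay disjoint. Triangles with a common hinge lie on different sides of it.

Let $F$ and $F'$ lie to the left and to the right of a cut edge $vv^*$, and put $e=v^*-v$. If $v$ has children, then the outer angle of the bundle of all children is the ray spanned by $e$. Hence $\la e,v-c(v)\ra>\frac12$. In any case the load $Y$ of the bundle $\{v\}$ at $v^*$ satisfies $\la e,v^*-c(Y)\ra\ge1$. By Lemma \ref{lem:Gap}, the point $\psi_{F'}(v^*)$ lies strictly to the right of the line $\psi_F(vv^*)$. So does $\psi_{F'}(v)$, unless $v$ is a leaf and its two images coincide. The third vertex of $F'$ is on the right as well. This settles the case of a common edge.

Finally let $F\cap F'=\{v\}$, with $F$ preceding $F'$. If there are no children between them, then they are joined by hinges at $v$. Their images meet only at the image of $v$, because the total angle there is less than $2\pi$. Otherwise the children between them form a bundle, with load $Y$ and vectors $\rho,\rho'$. Suppose that $\psi_F(v+\xi)=\psi_{F'}(v+\xi')$ with $v+\xi\in F$ and $v+\xi'\in F'$. By Lemma \ref{lem:Gap},
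$$
\xi'-\xi=\kappa(Y)(v-c(Y))^\perp+O(\tau)\bigl(\kappa(Y)+|\xi|+|\xi'|\bigr).
$$
The angles of $F$ and $F'$ at $v$ have no common ray, so $|\xi|+|\xi'|=O(|\xi'-\xi|)$. It follows that $|\xi|+|\xi'|=O(\kappa(Y))$ and
$$
\xi'=\xi+\kappa(Y)\,d,\qquad d=(v-c(Y))^\perp+O(\tau).
$$
Let $W$ be the closed angle swept counterclockwise from $\rho'$ to $\rho$. It contains $\xi$, and its interior does not contain $\xi'$. It is the intersection or the union of the half-planes $\la\cdot,(\rho')^\perp\ra\ge0$ and $\la\cdot,\rho^\perp\ra\le0$. By (\ref{eqn:Leaders}), the vector $d$ lies in the interior of both. Hence $\xi'$ lies in the interior of $W$, a contradiction.
\end{proof}

\section{Pointers and traps} \label{sec:Traps}
Here we describe two configurations that restrict admissible forests. Both are parts of a graded triangulation and are not subdivided further. In this section a forest is an admissible cut forest in a triangle whose interior contains the configuration together with its corners.

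\subsection{Pointers}
Take a triangle with a distinguished corner $v$. Stack a vertex $a_1$ in it, and then $a_0$ and $a_2$ in the two triangles at the edge $va_1$. For $i=1,2$ stack $b_i$ in $va_{i-1}a_i$. This creates four triangles $vba$ with $b=b_i$ and $a\in\{a_{i-1},a_i\}$. In each of them stack a vertex $z_1$, then $z_2$ in $vz_1a$, and then $z_3$ in $vz_1z_2$. We call $\{z_1,z_2,z_3\}$ a \emph{cell}. The only outside neighbors of a cell are $v$, $b$ and $a$. All $17$ new vertices are adjacent to $v$.

\begin{dfn}
The set $Z$ of new vertices is a \emph{pointer at $v$} if in each cell, for $i=1,2$, the vectors from $z_i$ to $a$ and to the other two vertices of the cell form pairwise acute angles.

A strip of width $\delta$ is \emph{adapted} to $Z$ if it contains $Z\cup\{v\}$ and if a Cartesian coordinate $\xi$ along the strip satisfies $\xi(y)>\xi(b_i)+3\delta$ for $i=1,2$ and all neighbors $y\ne v$ of $b_i$.
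\end{dfn}

\begin{lem} \label{lem:Pointer}
Suppose that the descendants of $b_1$ and $b_2$ lie in an adapted strip of width $\delta\ge1$. Then $v$ has a child in $Z$.
\end{lem}
\begin{proof}
Suppose not. Choose $i$ so that $v^*$ is not inside the triangle $va_{i-1}a_i$, and put $b=b_i$. Then $v$ is neither the parent nor a child of $b$.

We claim that $b$ is a leaf. Normalize $\xi(b)=0$. Every child $y$ of $b$ has $\xi(y)>3\delta$. If $y$ is not a leaf, then (\ref{eqn:Adm}) gives
$$
\xi(y)\bigl(\xi(y)-\xi(c(y))\bigr)<\delta^2+\tfrac12,
$$
and so $\xi(c(y))>2\delta$. If $b$ has children, then $c(b)$ is a convex combination of such points $y$ and $c(y)$, whence $\xi(c(b))>2\delta$. As $\xi(b^*)>3\delta$, we obtain $\la b^*-b,c(b)-b\ra>6\delta^2-\delta^2$, contrary to (\ref{eqn:Adm}).

One of the two cells adjacent to $b$ does not contain $b^*$. No vertex of this cell has the parent $v$ or $b$, so a directed path can leave the cell only through $a$. As there are no cycles, the cell does not contain $a^*$. It does not contain $v^*$ or $b^*$ either. Hence the descendants of its vertices lie in the cell.

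Now $z_3^*=z_j$ for $j=1$ or $2$. The descendants of $z_j$ lie in the cell, and its parent is $a$ or lies in the cell. This violates the angle rule.
\end{proof}

\subsection{Traps}
Subdivide a triangle $wuu'$ by three interior points $p,q,r$ into the triangles
\begin{equation} \label{eqn:Seven}
pqr,\qquad pwu,\quad quu',\quad ru'w,\qquad puq,\quad qu'r,\quad rwp,
\end{equation}
see Figure \ref{fig:Both}. This is the twisted triangulation familiar from the theory of coherent triangulations \cite{DRS}. In later steps place pointers $Z_p$, $Z_q$, $Z_r$ at $p$, $q$, $r$ in the triangles $pwu$, $quu'$, $ru'w$. We call $p,q,r$ the \emph{core} and put $p^+=r$, $r^+=q$, $q^+=p$.

\begin{dfn} \label{dfn:Trap}
This configuration is a \emph{trap} if the following holds.
\begin{enumerate}
\item \label{it:Coh} The triangles (\ref{eqn:Seven}) are the domains of linearity of a concave function that vanishes on the boundary of $wuu'$.
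\item \label{it:Acute} The triangle $pqr$ is acute.
\item \label{it:Dir} For $v$ in the core and $z\in Z_v$, the angle $zvy$ is greater than $\frac\pi2$ if $y=v^+$, and less than $\frac\pi2$ if $y$ is any other neighbor of $v$.
\item \label{it:Strip} Each of the three pointers has an adapted strip.
\item \label{it:Opp} For $z\in Z_p$ the vector $p-z$ points from $p$ into the triangle $rwp$. The vector $q-r$ points from $q$ into the triangle $puq$.
\end{enumerate}
\end{dfn}
We will scale the triangulation so that the strips have width at least $1$.

\begin{prp} \label{prp:Trap}
In an admissible forest, one of the corners $w,u,u'$ of a trap has its parent inside the trap.
\end{prp}
\begin{proof}
Suppose not. Then the vertices inside the trap have all their descendants inside. Let $v$ belong to the core.

If $v$ has a child in the core, then the leaders of its descendants lie in the core. By property \ref{it:Acute} and the angle rule, $v^*$ is not in the core.

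If $v$ has no child in the core, then its descendants lie in $Z_v$. If $v$ were a leaf, then the descendants of the vertices of $Z_v$ would lie in $Z_v\cup\{v\}$, and Lemma \ref{lem:Pointer} would give $v$ a child. So $v$ is not a leaf. By property \ref{it:Dir} and the angle rule, $v^*=v^+$.

Therefore $v^+$ has a child in the core if and only if $v$ has none. On a cycle of length three this is impossible.
\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.55,baseline=0]
\coordinate (w) at (-3,0); \coordinate (u) at (4,2.4); \coordinate (x) at (4,-2.4);
\coordinate (p) at (0,0); \coordinate (q) at (1.5,0.3); \coordinate (r) at (1.5,-0.6);
\fill[black!12] (p)--(w)--(u)--cycle (q)--(u)--(x)--cycle (r)--(x)--(w)--cycle;
\draw (w)--(u)--(x)--cycle (p)--(q)--(r)--cycle (w)--(p)--(u)--(q)--(x)--(r)--cycle;
\node[left] at (w) {$w$}; \node[right] at (u) {$u$}; \node[right] at (x) {$u'$};
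\node[above] at (p) {$p$}; \node[right] at (q) {$q$}; \node[below] at (r) {$r$};
\end{tikzpicture}
\hfill
\begin{tikzpicture}[xscale=0.5,yscale=1.2,baseline=0.6cm]
\draw (0,1)--(12,1) (1,0)--(12,0);
\draw (0,1)--(1,0)--(2,1)--(4,0)--(3,1)--(6,0)--(7,1)--(9,0)--(8,1)--(11,0);
\draw (3,1)--(5,0) (8,1)--(10,0);
\node[above] at (0,1) {$s'$}; \node[above] at (2.5,1) {$U_1$}; \node[above] at (7.5,1) {$U_2$};
\node[below] at (1,0) {$s$}; \node[below] at (4.5,0) {$V_1$}; \node[below] at (6,0) {$s_1$};
\node[below] at (9.5,0) {$V_2$}; \node[below] at (11,0) {$s_2$};
\end{tikzpicture}
\caption{{\em Left:} A trap; the pointers lie in the shaded triangles. {\em Right:} The beginning of a ladder. Both drawings are schematic.}
\label{fig:Both}
\end{figure}

\section{The triangulation of a formula} \label{sec:Formula}
We first express satisfiability in terms of monotone paths. Then we embed these paths in a graded triangulation.

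\subsection{Ladders}
Take two segments with a common right end $B$, the \emph{main rail} and the \emph{side rail}. Mark vertices on them with distinct horizontal coordinates, in the following order from left to right:
$$
s',\quad s=s_0,\quad U_1,\ V_1,\ s_1,\quad\ldots,\quad U_k,\ V_k,\ s_k,\quad B.
$$
Here $U_i$ and $V_i$ are non-empty lists of vertices. The side rail starts at $s'$ and carries the lists $U_i$. The main rail starts at the \emph{source} $s$ and carries the lists $V_i$ and the vertices $s_i$. Join $s'$ to $s$. For every $i$ join $s_{i-1}$ to the first vertex of $U_i$, the first vertex of $V_i$ to all of $U_i$, and the last vertex of $U_i$ to all of $V_i$ and to $s_i$.

This triangulation of $Bss'$ is a \emph{ladder}, see Figure \ref{fig:Both}. The pairs $(U_i,V_i)$ are its \emph{blocks}. The vertices other than $s'$, $s$, $B$ are \emph{rail vertices}. A \emph{sweep} is an edge path in the ladder from $s$ to $B$ that always moves to the right.

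\begin{lem} \label{lem:Sweep}
For every $i$, a sweep contains all of $U_i$ or all of $V_i$.
\end{lem}
\begin{proof}
The first vertex of the sweep to the right of $s_{i-1}$ is the first vertex of $U_i$ or of $V_i$. From a vertex of $V_i$ the sweep can only follow the main rail. From a vertex of $U_i$ other than the last, it can only follow the side rail or go to the first vertex of $V_i$.
\end{proof}

Conversely, choose one list in every block. Then the chosen lists, the vertices $s_i$ and $B$ form a sweep. We call such a sweep \emph{standard}.

\subsection{Tests}
De Berg and Khosravi \cite{BK} proved that satisfiability is NP-complete for formulas in conjunctive normal form of the following kind. Each clause has at most three literals, all positive or all negative. The formula comes with a drawing without crossings. In it the variables are disjoint segments of a horizontal line, the positive clauses are horizontal segments above the line, and the negative clauses are horizontal segments below it. Each occurrence of a variable in a clause is a vertical segment.

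By repeating occurrences we make every clause have exactly three, and we discard unused variables. We call the result a \emph{planar formula}. Order the positive occurrences from left to right, and remove the positive clauses in the order of their distance from the line. Then the occurrences of each clause are consecutive among those still present at its removal. The same holds for the negative clauses.

Let $\Phi$ be a planar formula with $m_+$ positive and $m_-$ negative clauses, and put $m=m_++m_-$. Take ladders numbered $-m_-,\ldots,m_+$ from bottom to top. The side rail is the upper rail in the ladders $j\ge0$ and the lower rail in the others. Put a \emph{test line} between any two consecutive ladders, one above the top ladder, and one below the bottom ladder. A \emph{test} is a pair of edges on rails next to the same test line. Given a sweep in every ladder, a rail vertex is \emph{free} if it lies on none of them. A test is \emph{passed} if one of its four endpoints is free.

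Ladder $0$ has a block for every variable. The upper list of this block has two consecutive vertices for each positive occurrence, and the lower list has two for each negative occurrence. A list that would be empty gets one vertex. In all other ladders every list has two vertices and so spans an edge.

Ladder $1$ has a block for every positive occurrence. The lower edge of this block forms a test with the edge of the occurrence in ladder $0$. For $j\ge1$, ladder $j$ has a block for every occurrence that remains after $j-1$ positive clauses have been removed. The $j$-th clause occupies three consecutive blocks. If their upper vertices are $u_1,\ldots,u_6$, then $u_2u_3$ and $u_4u_5$ form a test. The upper edge of every other block forms a test with the lower edge of the corresponding block in ladder $j+1$. The ladders $j<0$ treat the negative clauses in the same way, with upper and lower exchanged.

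The edges used in tests are pairwise disjoint. The tests at one test line can be ordered from left to right, consistently with the order of their edges on both adjacent rails.

\begin{lem} \label{lem:Sat}
If $\Phi$ is satisfiable, then there are standard sweeps that pass all tests. If any sweeps pass all tests, then $\Phi$ is satisfiable.
\end{lem}
\begin{proof}
Given a satisfying assignment, choose the lower list in the blocks of true variables and the upper list in the others. Then all tests are passed.

Conversely, let some sweeps pass all tests. Call a block \emph{open} if its upper list has a free vertex, and declare a variable true if its block in ladder $0$ is open. By Lemma \ref{lem:Sweep}, the lower list of an open block has no free vertex. So if a block in ladder $j\ge1$ is open, then so is the block below it with which it shares a test. The test of a positive clause makes one of its three blocks open. Hence the clause has a true variable. In the same way, every negative clause has a variable whose block in ladder $0$ has a free lower vertex. By Lemma \ref{lem:Sweep} this variable is false.
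\end{proof}

\subsection{The construction} \label{subsec:Constr}
Fix an integer $K\ge3$. Put $N=Km$ and $\ell=3m+5$. Let $X$ be a sufficiently large constant multiple of $m$, and put $H=(K+2)\ell X$. We begin with the \emph{skeleton}, which is everything except the pointers and traps. Steps that are not mentioned change nothing and have $h_j=0$.

\medskip\noindent
{\em Step 1.} Put
$$
A=(-2X,0),\quad B=(0,0),\quad C=(-X,H),\quad D_i=(-X,(i+1)\ell X)
$$
for $0\le i\le K$. Draw the path $D_0\ldots D_KC$ and join every $D_i$ to $A$ and $B$. Give the point $(x,y)=D_i$ the value $h_1=y(H-y)$. These values are positive and strictly concave in $y$, so $h_1$ is strictly concave across all interior edges.

The $2K$ triangles $BD_iD_{i+1}$ and $AD_iD_{i+1}$ are the right and the left \emph{chambers}. The shear $(x,y)\mapsto(x,y+(i+1)\ell x)$ maps $BD_iD_{i+1}$ to the triangle with corners $B$, $D=(-X,0)$ and $D'=(-X,\ell X)$. We subdivide this triangle and transfer the result to all right chambers. The left chambers are their mirror images in the line $x=-X$, \emph{with all step numbers increased by $100$.} By \emph{ray $k$} we mean the ray $y=-kx$, $x\le0$.

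\medskip\noindent
{\em Step 2.} Put vertices $t_0,\ldots,t_{m+1}$ at $x=-X+1$ on the rays $1,4,\ldots,\ell-1$. Draw the path $t_0\ldots t_{m+1}D'$ and join every $t_i$ to $B$ and $D$. The segments $t_iB$ are the test lines.

Let $h_2=k(2\ell-k)$ at the new vertex on ray $k$, and $h_2=0$ at the old vertices. Together with the value $0$ for the rays $0$ and $\ell$, these numbers are strictly concave in $k$. Hence the triangles at $B$ lift to faces of the upper convex hull. The remaining faces lie over the trapezoid $Dt_0t_{m+1}D'$. They form a fan at $D$, because $h_2(t_i)$ increases with $i$ while $h_2(D)=h_2(D')$.

\medskip\noindent
{\em Steps 3 and 4.} Each triangle $Bt_it_{i+1}$ receives one ladder, whose rails lie on the two rays through its interior. In step 3 stack the left end $s'$ of the side rail. In step 4 stack the source $s$, to the right of $s'$ on the other ray. It lies in a triangle $Bts'$ with $t\in\{t_i,t_{i+1}\}$. We call $sts'$ the \emph{rear triangle} of $s$.

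\medskip\noindent
{\em Step 50.} Insert the rail vertices and the edges of the ladders. For every test put two consecutive vertices $w^-$ and $w$ on its test line, with $w^-$ on the left, following the order of the tests. All horizontal coordinates are integers, and throughout the chamber they are ordered as follows:
\begin{equation} \label{eqn:Order}
D,D'\ <\ \mbox{all }t_i\ <\ \mbox{all }s'\ <\ \mbox{all }w^-,w\ <\ x_0\ <\ \mbox{sources}\ <\ \mbox{rail vertices}\ <\ B.
\end{equation}
Here $x_0$ is an integer, and all sources have the same horizontal coordinate. Join each $w$ to the ends of the two edges of its test. This gives two \emph{marked triangles} for every test. They do not overlap, since the orders agree. Complete the triangulation between consecutive rays arbitrarily, without new vertices.

\begin{lem}
There is a function $h_{50}$ as required in Definition \ref{dfn:Graded}, and it can be computed in polynomial time.
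\end{lem}
\begin{proof}
The triangles subdivided in this step are sectors at $B$ between consecutive rays. Within a sector the new triangles are linearly ordered away from $B$. The first has two sides on the rays, and each of the others has exactly one. Assign numbers $\lambda(e)$ to the edges on the rays so that $\lambda=0$ on the edges at $B$ and $\lambda$ increases strictly along the triangles of every sector. This can be done ray by ray, since each sector only prescribes how the numbers on the next ray interlace with those on the previous one. Only the order of the numbers matters, so we may take them to be integers of size $O(1)$.

On each ray let $h_{50}$ be the continuous function that vanishes at the left end and, on each edge $e$, agrees with an affine function whose value at $B$ is $\lambda(e)$. It is determined from left to right, and it vanishes at $B$ and on the rays $0$ and $\ell$. As a function of $|x|$ it satisfies $(h_{50}/|x|)'=-\lambda/x^2$, so its values are $O(1)$. Extend it affinely to the new triangles, and by zero outside the sectors. The affine functions of two consecutive triangles in a sector agree on their common edge, and the one farther from $B$ is larger at $B$ by at least $1$. This gives concavity across the edge, with a jump $\Theta(1)$.
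\end{proof}

Now \emph{multiply all horizontal coordinates, including $x_0$, by $100H$.} The whole picture still lies in the strip $0\le y\le H$. The remaining steps take place inside rear triangles and marked triangles.

\medskip\noindent
{\em Steps 5--21.} Place a pointer at each source in its rear triangle. Use Lemma \ref{lem:ExPointer}, with $e$ the centroid of this triangle and $\eta=H$. The point $e$ lies more than $60H$ to the left of the sources. Hence the pointer lies more than $20H$ to the left of them, and the strip $0\le y\le H$ is adapted to it.

\medskip\noindent
{\em Steps 51--68.} Turn every marked triangle $wuu'$ into a trap, inserting the core in step 51 and the pointers afterwards. Use Lemma \ref{lem:ExTrap}, with $o$ the midpoint of the section of the triangle by the line $x=x_0$, and keep all new vertices within distance $H$ of $o$. The function $h_{51}$ comes from property \ref{it:Coh} of Definition \ref{dfn:Trap}.

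\medskip
Each pointer at a source and each trap is described by boundedly many numbers: the coordinates and, for a trap, the widths of the strips and the values of $h_{51}$. The requirements on these numbers are open semialgebraic conditions of a fixed form, with integer parameters of size $O(1)$. By Lemma \ref{lem:Grid} they can all be met, in polynomial time, by numbers of size $O(1)$ with a common denominator $O(1)$. Dilating by this denominator, we obtain a graded triangulation $T(\Phi,K)$. The number of its triangles lies between $Km$ and a constant times $Km^2$.

In a right chamber the ranks are as follows.
$$
\begin{array}{c|c|c|c||c|c|c|c}
t_i&s'&s&\mbox{pointer at }s&w^-,w&\mbox{rail vertices}&\mbox{core}&\mbox{pointer in a trap}\\ \hline
4&6&8&10\mbox{--}42&52&53,\,54&102&104\mbox{--}136
\end{array}
$$
In a left chamber they are larger by $200$. We call the vertices in the first four columns \emph{heavy}.

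A vector $(x,y)$ is \emph{shallow} if $|y|<|x|$. Two shallow vectors have a positive scalar product if they point to the same side, left or right, and a negative one otherwise. By construction, the vector between two skeleton vertices with different horizontal coordinates is shallow. So is the vector between a skeleton vertex and a vertex inside a trap, and the vector from a source or a rail vertex to any pointer at a source in the same chamber. By Lemma \ref{lem:ExTrap}, the vector $q-p$ in a trap of a right chamber is shallow and points to the right.

\section{Proof of Theorem \ref{thm:Gap}} \label{sec:Proof}
We deduce Theorem \ref{thm:Gap} from the following statement.

\begin{thm} \label{thm:Red}
Let $\Phi$ be a planar formula and let $P=P(T(\Phi,K))$. If $\Phi$ is satisfiable, then $P$ has a net that is a simple polygon. Otherwise $\nu(P)\ge K-1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:Gap}]
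By \cite{BK} we may assume that $\Phi$ is planar, with $m$ clauses. The number of faces satisfies $Km\le n\le c_0Km^2$ with an absolute integer constant $c_0\ge3$. Take $K=(c_0m^2)^{\lceil2/\epsilon\rceil}$. Then
$$
n^{1-\epsilon}\le K^{1-\epsilon/2}\le K/3<K-1.
$$
After dilation by $\tau^{-J-1}$ the vertices of $P$ have integer coordinates, bounded by a fixed power of $N=Km\le n$. The construction takes time polynomial in $N$.
\end{proof}

The two parts of Theorem \ref{thm:Red} are proved in the next two subsections.

\subsection{From an unfolding to an assignment}
Consider a non-overlapping unfolding of $P$ with $k\le K-2$ pieces. We have to show that $\Phi$ is satisfiable. We start with a counting argument of the kind used in \cite{Bern,BG,DDE}.

\begin{lem}
There is a chamber inside which the cut edges form a cut forest.
\end{lem}
\begin{proof}
The hinges form a forest with $k$ components in the dual graph. By planar duality, the cut edges form a connected spanning graph with $k-1$ independent cycles.

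Suppose that the cut edges inside every chamber contain a cycle or a path between two corners. Choose one for each chamber, and add them one at a time. Each of them creates a new independent cycle, unless it joins two corners that were not yet connected. There are $K+3$ corners in all, so the exception occurs at most $K+2$ times. Hence $k-1\ge2K-(K+2)$, a contradiction.

So some chamber contains neither. By connectedness, each vertex inside it is joined to exactly one corner, by exactly one path of cut edges inside the chamber.
\end{proof}

By Proposition \ref{prp:Nec} this forest is admissible. We work in it from now on. Up to exchanging left and right, the chamber is a right one.

\begin{lem} \label{lem:Forced}
For every source $s$, the path $s,s^*,s^{**},\ldots$ is a sweep.
\end{lem}
\begin{proof}
Let $v$ be a rail vertex with a heavy descendant. The leaders of its descendants are heavy, so by (\ref{eqn:Order}) they are seen from $v$ in shallow directions to the left. All edges at $v$ are shallow. By the angle rule, $v^*$ lies to the right of $v$. Every neighbor of $v$ on a test line or inside a trap lies to the left. So $vv^*$ is an edge of the ladder. Consequently, if the parent of a source is a rail vertex of its ladder, then the path from this source is a sweep.

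Let $s$ be a source that has no source among its descendants. By Lemma \ref{lem:Pointer} it has a child in its pointer. So the leaders of its descendants are heavy, and they are not sources. They are thus seen from $s$ in shallow directions to the left. The same is true of all neighbors of $s$, except for two rail vertices of its ladder. By the angle rule, $s^*$ is one of these two, and the path from $s$ is a sweep.

A sweep contains no second source. If some source descended from another one, then so would a source without sources among its own descendants, which we have just excluded. Hence the preceding paragraph applies to all sources.
\end{proof}

Consider a test and its two traps. The parent of their common corner $w$ lies inside at most one of them. By Proposition \ref{prp:Trap}, a rail vertex at a corner of the other trap has its parent inside that trap. This vertex lies on none of the sweeps of Lemma \ref{lem:Forced}. Thus these sweeps pass all tests, and $\Phi$ is satisfiable by Lemma \ref{lem:Sat}.

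\subsection{From an assignment to a net}
Let $\Phi$ be satisfiable. Take standard sweeps that pass all tests. We define a cut forest in $\Delta$, writing $v\to v^*$. First put $D_i\to A$ for all $i$. In the right chambers use the following rules, and in the left chambers their mirror images.
\begin{enumerate}
\item Every vertex of a pointer at $v$ has the parent $v$. In every trap $r\to q$.
\item Every $t_i$ has the parent $D$, and every $s'$ has an adjacent $t_i$ as its parent.
\item Every vertex of a sweep, except $B$, has the next one as its parent.
\item If a trap has free corners, then choose one of them, say $\bar u$, and put $\bar u\to q\to p\to w$. Otherwise put $w\to p\to q\to u$. The second case occurs at most once for each $w$, because its test is passed.
\item Every $w^-$, and every $w$ that has no parent yet, has its right neighbor on the test line as its parent.
\item A remaining free vertex of $U_i$ has the first vertex of $V_i$ as its parent. A remaining free vertex of $V_i$ has the last vertex of $U_i$ as its parent.\end{enumerate}
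There are no cycles, since the path from a vertex $w$ or from a vertex of a sweep moves to the right until it reaches $B$. All free vertices are leaves, and $C$ has no children. By Proposition \ref{prp:Suff}, the following lemma completes the proof of Theorem \ref{thm:Red}.

\begin{lem}
All bundles at interior vertices are safe.
\end{lem}
\begin{proof}
Say that a bundle at $v$ \emph{comes from the left} if the leaders of its load and one of its members are seen from $v$ in shallow directions to the left. Such a bundle is safe if $v^*$, or a child outside the bundle, is seen in a shallow direction to the right: take the two edges for $\rho$ and $\rho'$. The same holds with left and right exchanged. We go through the vertices that can have children, omitting the interiors of the left chambers.

{\em The vertices $D_i$, $i<K$.} Their children are vertices $t_j$ of a right and of a left chamber. A bundle with a child from the right chamber comes from the right, by comparison of ranks, and the parent $A$ is on the left. Any other bundle comes from the left, and there is a child on the right outside it.

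{\em The vertices $t_i$, $s$ and $w^-$.} At $t_i$ all bundles come from the right, and the parent is on the left. At $s$ all bundles come from the left, and the parent is on the right. The same is true at $w^-$, where the leaders are preceding vertices of the test line.

{\em The vertices $w$.} The parent is on the right. A bundle that contains $w^-$ has leaders of rank $52$ and comes from the left. The leaders of any other bundle are free corners of traps. It comes from the right, and $w^-$ is a child outside it on the left.

{\em The rail vertices of a sweep.} A bundle that contains the preceding vertex of the sweep has the leader $s$. It comes from the left, and the parent is on the right. For any other bundle both edges of the sweep lie in the outer angle, so it suffices that the bundle come from one side. If it contains the vertex $q$ of a trap, then its leaders lie on a test line, and it comes from the left. Otherwise it consists of free vertices of a single list, and these all lie on the same side.

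{\em The core of a trap.} At $r$ all children lie in $Z_r$. By property \ref{it:Dir} of Definition \ref{dfn:Trap} we can take an edge of the bundle for $\rho$, and $\rho'=q-r$.

The vertices $p$ and $q$ lie on the path of rule 4, whose edges are shallow and point to the same side. Consider first a bundle that contains the preceding vertex of this path. Its leaders are $\bar u$ if the path moves to the left, and $w$ together with some preceding vertices of the test line if it moves to the right. In both cases the bundle comes from the side opposite to the parent.

Any other bundle lies on one side of the path. Its outer angle contains the whole angle on the other side, including the two edges of the path. At $p$ such a bundle lies in $Z_p$; take one of its edges for $\rho$, and $\rho'=-\rho$. At $q$ it may contain $r$. Then $r$ is the only leader, and we take $\rho=r-q$ and $\rho'=-\rho$. In these two cases $\rho'$ lies in the outer angle by property \ref{it:Opp}. Finally, a bundle at $q$ may lie in $Z_q$; take one of its edges for $\rho$, and $\rho'=p-q$. For the bundles in $Z_p$ and $Z_q$ the required signs follow from property \ref{it:Dir}.
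\end{proof}

\section{Lemmas from plane geometry} \label{sec:Lemmas}
It remains to show that pointers and traps exist, and that they can be placed on a grid of polynomial size. In the first two lemmas the coordinates are real numbers.

\begin{lem} \label{lem:ExPointer}
Let $v$ be a corner and $e$ an interior point of a triangle, and let $\eta>0$. Then the triangle contains a pointer at $v$ whose vertices $a_i$, $b_i$ and $z_i$ are at distance less than $\eta$ from $e$, $\frac12(v+e)$ and $\frac14(v+3e)$, respectively.
\end{lem}
\begin{proof}
Take $a_1=e$, then $a_0$ and $a_2$ close to $e$, and then $b_1$ and $b_2$ close to $\frac12(v+e)$. In a triangle $vba$ take $z_1$ close to the midpoint of $ba$. The angle $vz_1a$ is then obtuse. Hence the circle about $a$ through $z_1$ enters the triangle $vz_1a$ at $z_1$. Take $z_2$ on this arc, close to $z_1$. The triangle $az_1z_2$ is isosceles, so its angles at $z_1$ and $z_2$ are acute. The required angles are therefore acute if $z_3$ is close enough to the midpoint of $z_1z_2$.
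\end{proof}

If $\eta$ is small compared with $|e-v|$, then the strip of width $2\eta$ about the line $ve$ is adapted to this pointer, and all its vertices are seen from $v$ in directions close to $e-v$.

\begin{lem} \label{lem:ExTrap}
Let $o$ be an interior point of a triangle $wuu'$ such that $u-o$ and $u'-o$ form angles less than $\frac\pi4$ with $o-w$. Then $wuu'$ can be made into a trap whose new vertices are arbitrarily close to $o$, and in which $q-p$ is a positive combination of $o-w$ and $u-o$.
\end{lem}
\begin{proof}
Choose Cartesian coordinates with origin $o$ so that $w$, $u$, $u'$ lie on the rays spanned by $(-1,0)$, $(1,a)$, $(1,-b)$. Here $0<a,b<1$. For a small $\lambda>0$ put
$$
p=(0,0),\qquad q=\lambda(3,a),\qquad r=\lambda(3,-2b).
$$
This triangle is acute, and $q-p$ has the required direction.

To obtain property \ref{it:Coh}, consider the linear functions
$$
f_p=-\frac ya,\qquad f_q=-x,\qquad f_r=\frac yb,\qquad g=-\frac x2+\theta y,
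$$
where $\theta>0$ is small and independent of $\lambda$. Lift the corners by $f=\min(f_p,f_q,f_r)$ and the core by $g$, and take the upper convex hull. Since $g>f$ at the corners, $pqr$ lifts to a face.

The functions $f_p$, $f_q$, $f_r$ agree with $f$ on the sides $wu$, $uu'$, $u'w$, respectively, and exceed $f$ at the opposite corner. Direct substitution shows that for each $v$ in the core the maximum of $g-f_v$ over the core is attained at $v$ alone. Let $d_v$ be the distance to the line of the corresponding side. The face of the hull at this side lies in the graph of $f_v+\mu d_v$, where $\mu$ is the maximum of $(g-f_v)/d_v$ over the core. Indeed, $\mu$ tends to $0$ with $\lambda$, so the opposite corner stays strictly below this graph. As $\lambda\to0$, the three values of $d_v$ on the core have the same positive limit. So for small $\lambda$ this maximum is again attained at $v$ alone. Thus $pwu$, $quu'$, $ru'w$ lift to faces, and the three triangles left over in (\ref{eqn:Seven}) are the remaining ones. Subtracting an affine function gives property \ref{it:Coh}.

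Put $\alpha=\arctan a$, $\alpha'=\arctan\frac a3$, $\beta=\arctan b$, $\beta'=\arctan\frac{2b}3$. Then
$$
0<\alpha'<\alpha<\tfrac\pi4,\qquad 0<\beta'<\beta<\tfrac\pi4 .
$$
The following table lists the directions of the edges at $v$ in the limit $\lambda\to0$, together with a direction $\omega_v$.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c|c}
v&\mbox{to the two corners}&\mbox{to }v^{++}&\mbox{to }v^+&\omega_v\\ \hline
p&\pi,\ \ \alpha&\alpha'&-\beta'&\frac12(\pi+\alpha')\\
q&\alpha,\ -\beta&-\frac\pi2&\pi+\alpha'&-\frac12\beta\\
r&2\pi-\beta,\ \ \pi&\pi-\beta'&\frac\pi2&\frac12(3\pi-\beta-\beta')
\end{array}
$$
In each row, $\omega_v$ points into the triangle reserved for $Z_v$. It forms an acute angle with the first three directions and an angle greater than $\frac\pi2$ with the fourth. Besides, $\omega_p+\pi$ lies between $\pi$ and $2\pi-\beta'$, and $\frac\pi2$ lies between $\alpha$ and $\pi+\alpha'$. All these inequalities are strict, so they persist for a small fixed $\lambda$. Now apply Lemma \ref{lem:ExPointer} at each $v$, with $e$ close to $v$ in the direction $\omega_v$ and with $\eta$ small compared with $|e-v|$. This gives properties \ref{it:Dir}, \ref{it:Strip} and \ref{it:Opp}.
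\end{proof}

The last lemma is a standard consequence of quantifier elimination, compare \cite{BPR}.

\begin{lem} \label{lem:Grid}
Let $E\subset\R^k\times\R^l$ be a fixed semialgebraic set defined over $\mathbb Q$. Every sufficiently large integer $\gamma$ has the following property. If $M\ge2$ is an integer, $a\in\Z^k$, $|a|\le M$, and the fiber $E_a$ has an interior point, then $E_a$ contains a point of $M^{-\gamma}\Z^l$ of norm at most $M^\gamma$. Such a point can be found in time polynomial in $M$.
\end{lem}
\begin{proof}
Let $\rho(a)$ be the supremum of those $\rho\in(0,1]$ for which $E_a$ contains a ball of radius $\rho$ whose center has norm at most $1/\rho$. By the Tarski--Seidenberg theorem, the graph of this function is described by the signs of finitely many fixed integer polynomials. Substitute $a$ into them. Since they now describe a single point, one of the resulting polynomials is non-zero and has the root $\rho(a)>0$. Its coefficients are integers bounded by a fixed power of $M$. Hence $1/\rho(a)$ is bounded by a fixed power of $M$, and the first claim follows. As $l$ is fixed, there are only polynomially many grid points to try.
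\end{proof}

\end{document}
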